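\documentclass[a4paper]{article}
\usepackage[margin=1.4in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}{Fact}

\newcommand{\dom}{\mathsf{dom}}
\newcommand{\vars}{\mathsf{vars}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\wt}{\mathsf{weight}}
\newcommand{\boards}{\mathfrak X}

\title{From Depth to Memory: Exponential Time--Space Trade-offs for
Monotone Circuits and Cutting Planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Suppose that a function of $N$ variables has a monotone circuit of polynomial
size. Must it have a reasonably small monotone circuit which stores only, say,
$N^{100}$ intermediate values at a time? We show that the answer is no. For every
constant $c$ we give a function with monotone circuits of size $N^{c+3}$ for which
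every monotone circuit of space $N^c$ has size $2^{N^{\Omega(1)}}$, even if its
gates compute arbitrary monotone real functions. We prove the same trade-off
between length and space for cutting planes, with no bound on the coefficients.
The published time--space trade-offs for these models apply only to sublinear
space. Our proof has a parallel in the idea, used by Vinall-Smeeth to pass from quantifier
depth to quantifier number, of forcing a split at every step of a long pebble
game. The main new tool is a lifting argument for the index gadget which remains
effective when the memory is much larger than the input.
\end{abstract}

\section{Introduction}

A circuit can be read as a program which evaluates its gates one after another.
Its size is then the running time, and its \emph{space} is the largest number of
intermediate values that have to be stored at once. Monotone circuits, and in
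particular those whose gates may be real functions such as $\min$, $\max$ and $+$,
are a standard model of dynamic programming. Here space corresponds to the size of
the table. On its own it is a trivial measure: by working through a disjunctive
normal form we can compute any monotone function in space two, at the price of
exponential time.

The situation is similar for \emph{cutting planes}, the proof system which refutes
a CNF formula by deriving linear inequalities. The space of a refutation is the
largest number of inequalities kept in memory. Galesi, Pudl\'ak and Thapen
\cite{GPT} showed that every unsatisfiable CNF formula has a refutation of space
five, again of exponential length. In both models, then, the real issue is how
much space a \emph{fast} computation needs.

This work concerns the following question: can an exponential slow-down be forced
by a space bound that is far \emph{larger} than the input? Trade-offs of this kind
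are called \emph{supercritical}. The problem of finding time--space trade-offs
above linear space arose first for resolution, see \cite[Open Problem 17]{Nor}.
Beame, Beck and Impagliazzo \cite{BBI} gave such a trade-off, and Beck,
Nordstr\"om and Tang \cite{BNT} extended it to polynomial calculus. On their
formulas the slow-down is superpolynomial, but at most quasi-polynomial. For
cutting planes and monotone circuits we know of no published trade-off which
reaches superlinear space. We answer the question for both models.

\begin{theorem} \label{thm: circuits}
For every $\varepsilon>0$ there is a $\delta>0$ such that, for every $c\ge 1$ and
all sufficiently large $N$, there is a monotone function
$f:\{0,1\}^N\to\{0,1\}$ with the following properties.
\begin{enumerate}
\item $f$ has a monotone Boolean circuit of size at most $N^{(1+\varepsilon)c+2}$.
\item Every monotone real circuit for $f$ of space at most $N^c$ has size at least
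$2^{N^\delta}$.
\end{enumerate}
\end{theorem}

\begin{theorem} \label{thm: cp}
For every $\varepsilon>0$ there is a $\delta>0$ such that, for every $c\ge 1$ and
all sufficiently large $N$, there is a $6$-CNF formula with at most $N$ clauses
and the following properties.
\begin{enumerate}
\item It has a resolution refutation of length at most $N^{(1+\varepsilon)c+2}$.
\item Each of its semantic cutting planes refutations of space at most $N^c$ has
length at least $2^{N^\delta}$.
\end{enumerate}
\end{theorem}

The circuits and formulas are explicit. For $\varepsilon=1$ we may take
$\delta=1/72$, whatever the value of $c$. For $\varepsilon=1/c$ the upper bounds
become $N^{c+3}$. Since size bounds space, this locates the threshold up to a
factor of $N^3$: space $N^{c+3}$ permits polynomial time, while space $N^c$ forces
exponential time.

The broad aim of lifting depth to size is suggested by work in finite model theory. Vinall-Smeeth \cite{VS}
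turns lower bounds on quantifier depth in existential-positive $k$-variable logic
into exponential lower bounds on the number of quantifiers. His construction has
two parts. Dummy elements let Duplicator brush off any move that Spoiler has not
prepared, so that elements become \emph{active} only one step at a time. A gadget
then makes Spoiler split the game at each of these steps. The number of quantifiers
is therefore exponential in the number of steps, and this can be shown by following
just one part of each split.

Our argument has similar features, but faces a new obstacle. The game in \cite{VS} is played on
a tree, so no work is ever reused, whereas a circuit of space $N^c$ can remember
the outcomes of $N^c$ subgames. We therefore need splits with more parts than there
is room for in memory. To obtain them we use a formula on which Spoiler must carry
$k$ pebbles along a long path, and we replace each variable by an index gadget with
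$m$ pointer values. Each step then has $m^k$ cases. The bulk of the work is to show
that these cases cannot be stored in a much more compact form. Counting clauses
does not achieve this, since one inequality, or one real number, can stand for
exponentially many clauses.

After fixing notation in Section~\ref{s: prelims}, we reduce both theorems in
Section~\ref{s: triangle} to a statement about a single model, triangle
refutations. Section~\ref{s: formula} describes the formula and Duplicator's
positions on it. The lower bound is in Section~\ref{s: lb}. There we first show that
fixing the pointers at random turns a short triangle refutation into a sequence of
shallow decision trees, and we then analyse this sequence by a binary search
through time. One counting lemma is proved in the appendix.

\subparagraph{Related Work}
Time--space trade-offs for cutting planes were developed by Huynh and Nordstr\"om
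\cite{HN}, by G\"o\"os and Pitassi \cite{GP} and by de Rezende, Nordstr\"om and
Vinyals \cite{dRNV}. The last of these obtains exponential trade-offs for
sublinear space. The common method is a binary search over the configurations of a
refutation. From length $L$ and space $S$ it produces a communication protocol with
about $\log L$ rounds and $S$ comparisons per round. Such a protocol is trivial
once $S$ exceeds the number of variables. We keep the binary search, but we do not
analyse it as a communication protocol. For resolution, exponential trade-offs at
sublinear space are due to Ben-Sasson and Nordstr\"om \cite{BN}.

Supercritical trade-offs are known for several other pairs of measures, see for
instance \cite{Raz16, BerN, BLV}. Closest to Theorem~\ref{thm: circuits} are two
results on size versus \emph{depth}. G\"o\"os, Maystre, Risse and Sokolov
\cite{GMRS} give a function with monotone circuits of quasi-polynomial size which
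needs exponential size in polynomial depth. De Rezende, Fleming, Janett,
Nordstr\"om and Pang \cite{dRFJNP} give a function with monotone circuits of
polynomial size for which a superlinear depth bound causes a polynomial blow-up.
Both papers also treat cutting planes. A circuit of small space can be very deep,
so these results do not yield ours.

Several of our tools are borrowed. The passage from formulas to monotone functions
goes back to Raz and McKenzie \cite{RM}. Triangle refutations are the protocols of
\cite{HP, GGKS} with a space measure added. Garg, G\"o\"os, Kamath and Sokolov
\cite{GGKS} proved size lower bounds for them by lifting resolution width, and the
removal of small sets of inputs in Section~\ref{ss: clean} follows their approach.
Lemma~\ref{lem: few} is in the spirit of the bounds on minimal members of closed
families in \cite{Raz85, AB}. Its proof is Rossman's sunflower argument via
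Janson's inequality \cite{Ros}; sunflowers were brought into lifting in
\cite{LMMPZ}. Lemma~\ref{lem: switch} is modelled on the switching lemma
\cite{Has}, and Lemma~\ref{lem: restore} is the density restoring step of
\cite{GLMWZ}. Finally, our formula is a relative of the coloured local search
principle \cite{KST, Tha}. The new ingredient that lets these tools control
superlinear space is Lemma~\ref{lem: gap}.

\section{Preliminaries} \label{s: prelims}

\subparagraph{Assignments and Formulas}
We write $[n]$ for $\{1,\dots,n\}$, and logarithms are to base two. For a tuple $x$
and a set of indices $I$ we write $x_I$ for the restriction of $x$ to $I$. An
\emph{assignment} $\rho$ is a partial map from variables to $\{0,1\}$, and
$|\rho|:=|\dom(\rho)|$. We say that $\rho$ \emph{forces} a Boolean function if the
function is $1$ on every total extension of $\rho$. The set of variables of a clause
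$C$ is $\vars(C)$, and $|F|$ is the number of clauses of a CNF formula $F$.

\subparagraph{Monotone Circuits}
A \emph{monotone real circuit} \cite{Pud} of size $L$ is a sequence of gates
$g_1,\dots,g_L$. Each gate applies a function $\mathbb R^2\to\mathbb R$,
non-decreasing in both arguments, to input variables or earlier gates. The circuit
computes $f$ if $g_L$ agrees with $f$ on all Boolean inputs. It is a \emph{monotone
Boolean circuit} if it uses only $\wedge=\min$ and $\vee=\max$. Gate $g_j$ is
\emph{stored at time} $t$ if $j=t$, or if $j<t$ and $g_j$ is an argument of a gate
after $g_t$. The \emph{space} of the circuit is the largest number of gates stored
at any one time. Input variables may be read again and again, and take no space.

\subparagraph{Resolution and Cutting Planes}
The resolution rule derives $C\vee C'$ from $C\vee u$ and $C'\vee\neg u$. A
resolution refutation of $F$ derives the empty clause from the clauses of $F$. Its
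\emph{length} is its number of clauses, and its \emph{width} is the largest number
of literals in one of them.

We identify a clause with the inequality saying that its literals sum to at least
one, where $\neg u$ is read as $1-u$. A \emph{semantic cutting planes refutation}
of $F$ of length $L$ is a sequence $M_0=\emptyset,M_1,\dots,M_L$ of sets of linear
inequalities with $M_t\subseteq M_{t-1}\cup\{g_t\}$. Each $g_t$ is a clause of $F$
or is implied, over $\{0,1\}$, by at most two members of $M_{t-1}$. The last
inequality $g_L$ lies in $M_L$ and is $0\ge1$. The \emph{space} of the refutation is
$\max_t|M_t|$. The usual rules of cutting planes are special cases of the semantic
rule, as is resolution.

\subparagraph{Chains}
To keep clauses short we write a disjunction $l_1\vee\dots\vee l_t$, where $t\ge2$,
as a \emph{chain}. This uses fresh variables $d_1,\dots,d_{t-1}$ and consists of
\[
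l_1\vee d_1,\qquad \neg d_{j-1}\vee l_j\vee d_j\quad(1<j<t),\qquad
\neg d_{t-1}\vee l_t .
\]
If $l_o$ is true, then the chain is satisfied by setting $d_j=1$ exactly for $j<o$.
Suppose we have clauses $E_j\vee\neg l_j$ for $j\in[t]$, where
$E:=E_1\vee\dots\vee E_t$ has $w$ distinct literals and shares no variable with the
chain. By resolving along the chain from left to right we derive $E$ in $O(t)$
steps and width at most $w+2$.

\section{Triangle Refutations} \label{s: triangle}

In this section we introduce the model for which we prove our lower bound. We then
show how a narrow resolution refutation gives rise to the functions and formulas of
our main theorems.

\subsection{Description of the Model}

Let $F$ be a CNF formula whose variables we identify with $[n]$, and let $m\ge2$.
Put
\[
X:=[m]^n \qquad\text{and}\qquad Y:=\{0,1\}^{[n]\times[m]} .
\]
Thus $x\in X$ gives a pointer for each variable, and $y\in Y$ gives an array of $m$
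bits for each variable. Together they determine a total assignment $y[x]$, which
maps $u$ to $y_{u,x_u}$. This is the \emph{index gadget}.

A \emph{line} $g$ is a pair of functions $\alpha_g:X\to\mathbb R$ and
$\beta_g:Y\to\mathbb R$. Its \emph{triangle} is
\[
\Delta_g:=\{(x,y)\in X\times Y \mid \beta_g(y)<\alpha_g(x)\}.
\]

\begin{definition}
A \emph{triangle refutation} of $(F,m)$ of length $L$ is a sequence
$M_0=\emptyset,M_1,\dots,M_L$ of sets of lines with
$M_t\subseteq M_{t-1}\cup\{g_t\}$, where each $g_t$ is of one of two kinds.
\begin{enumerate}
\item An \emph{axiom}: there is a clause of $F$ which is falsified by $y[x]$ for
every $(x,y)\in\Delta_{g_t}$.
\item An \emph{inference}: $\Delta_{g_t}\subseteq\Delta_{g'}\cup\Delta_{g''}$ for
some $g',g''\in M_{t-1}$.
\end{enumerate}
We require that $g_L\in M_L$ and $\Delta_{g_L}=X\times Y$. The \emph{space} of the
refutation is $\max_t|M_t|$.
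\end{definition}

In particular, a line with an empty triangle counts as an axiom.

\subsection{Upper Bounds}

The constructions in the next lemma are standard \cite{RM,GGKS}. We include them
because we need to keep track of space.

\begin{lemma} \label{lem: transfer}
Let $F$ be a $3$-CNF formula in $n$ variables with a resolution refutation of
length $L_0$ and width $w$, and let $m\ge2$.
\begin{enumerate}
\item There is a function of at most $|F|m^3$ variables which has a monotone
Boolean circuit of size $O(L_0m^{w+1})$. Any monotone real circuit for it of size
$L$ and space $S$ yields a triangle refutation of $(F,m)$ of length at most $3L$
and space at most $S+2$.
\item There is a $6$-CNF formula with at most $|F|m^3+nm$ clauses which has a
resolution refutation of length $O(L_0m^{w+1})$. Any semantic cutting planes
refutation of it of length $L$ and space $S$ yields a triangle refutation of
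$(F,m)$ of length $L$ and space at most $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that, in the given refutation, $E$ is obtained by resolving $E'$ and $E''$
on $u$. Given $a\in[m]^{\vars(E)}$ and $b\in[m]$, extend $a$ by $u\mapsto b$. We
write $a'_b$ and $a''_b$ for the restrictions of the result to $\vars(E')$ and
$\vars(E'')$.

For (1), take an input variable $G_{C,a}$ for every $C\in F$ and
$a\in[m]^{\vars(C)}$. For each derived clause $E$ and each $a\in[m]^{\vars(E)}$ put
\[
G_{E,a}:=\bigvee_{b\in[m]}\bigl(G_{E',a'_b}\wedge G_{E'',a''_b}\bigr),
\]
and let $f$ be the function obtained at the empty clause. This defines a circuit of
the required size.

To $x\in X$ associate the input which sets $G_{C,a}=1$ iff $a=x_{\vars(C)}$. By
induction $G_{E,x_{\vars(E)}}=1$ for every $E$, so $f$ is $1$ on this input. To
$y\in Y$ associate the input which sets $G_{C,a}=1$ iff the assignment
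$u\mapsto y_{u,a_u}$ satisfies $C$. By induction and the soundness of resolution,
$G_{E,a}=1$ implies that $u\mapsto y_{u,a_u}$ satisfies $E$. So $f$ is $0$ on this
input.

Now take a monotone real circuit for $f$. For each gate or input variable $g$, let
$\alpha_g(x)$ and $\beta_g(y)$ be its values on the inputs associated to $x$ and
$y$. If $(x,y)$ lies in the triangle of the input variable $G_{C,a}$, then
$a=x_{\vars(C)}$ and $y[x]$ falsifies $C$. So input variables are axioms. By
monotonicity the triangle of a gate is covered by the triangles of its arguments,
and the triangle of the last gate is $X\times Y$. To simulate a gate we add the
lines of those of its arguments which are input variables. We then add the line of
the gate and keep only the lines of stored gates.

For (2), take variables $\xi_{u,b}$ and $\eta_{u,b}$ for $u\in[n]$ and $b\in[m]$.
For a clause $E$ and $a\in[m]^{\vars(E)}$, obtain $E^a$ from $E$ by replacing each
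variable $u$ by $\eta_{u,a_u}$ and adding the literals $\neg\xi_{u,a_u}$ for
$u\in\vars(E)$. Our formula consists of all $C^a$ with $C\in F$, together with a
chain for $\xi_{u,1}\vee\dots\vee\xi_{u,m}$ for each $u$. Resolving $(E')^{a'_b}$
and $(E'')^{a''_b}$ gives $E^a\vee\neg\xi_{u,b}$. From these $m$ clauses the chain
of $u$ gives $E^a$ in $O(m)$ steps. This proves the upper bound.

A pair $(x,y)$ determines values for all the new variables. We set $\eta=y$, set
$\xi_{u,b}=1$ iff $b=x_u$, and set the chain variables, depending only on $x$, so
that the chains hold. Any inequality can be rearranged as
$\beta_g(y)\ge\alpha_g(x)$, and $\Delta_g$ is then the set of pairs violating it.
The triangle of a chain clause is empty, as is that of an inequality derived from
no premises. If $(x,y)$ violates $C^a$, then $y[x]$ falsifies $C$. Every other step
is an inference.
\end{proof}

\section{The Path Formula} \label{s: formula}

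We next define the formula to which Lemma~\ref{lem: transfer} will be applied. It
describes a layered graph in which each vertex may have any of $k$ properties. The
source has them all, every vertex outside the last layer hands its properties on to
a successor, and yet no vertex in the last layer has them all.

\subsection{Definition of the Formula}

Fix integers $2\le k\le r$ and put
\[
D:=3r,\qquad H:=kr+2D,\qquad T:=H+D .
\]
The vertices are arranged in layers $0,\dots,T$. Layer $0$ contains only the
\emph{source} $s$, and every other layer contains $4D$ vertices. The \emph{options}
of a vertex in layer $t<T$ are the vertices in layer $t+1$. The options of a vertex
in layer $T$ are the elements of $[k]$.

Each vertex $v$ has a variable $p_{v,i}$ for every $i\in[k]$ and a variable
$e_{v,o}$ for every option $o$. The $3$-CNF formula $F_{r,k}$ has the following
clauses.
\begin{itemize}
\item $p_{s,i}$, for $i\in[k]$.
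\item A chain for $\bigvee_o e_{v,o}$, for every vertex $v$.
\item $\neg e_{v,v'}\vee\neg p_{v,i}\vee p_{v',i}$, for $v$ outside layer $T$, $v'$
an option of $v$ and $i\in[k]$.
\item $\neg e_{v,i}\vee\neg p_{v,i}$, for $v$ in layer $T$ and $i\in[k]$.
\end{itemize}
We say that $v$ \emph{owns} the variables $p_{v,i}$ and $e_{v,o}$ and the fresh
variables of its chain. The number of variables $n$ satisfies $r\le n=O(kr^3)$, and
$|F_{r,k}|=O(k^2r^3)$.

\begin{lemma} \label{lem: narrow}
$F_{r,k}$ has a resolution refutation of length $O(k^2r^3)$ and width at most
$k+2$.
\end{lemma}

\begin{proof}
We derive $E_v:=\bigvee_{i\in[k]}\neg p_{v,i}$ for every $v$, starting from the
last layer. There $E_v$ follows from the chain of $v$ and the clauses
$\neg e_{v,i}\vee\neg p_{v,i}$. For any other $v$ and any option $v'$ of $v$, we
turn $E_{v'}$ into $E_v\vee\neg e_{v,v'}$ by $k$ resolution steps of width $k+1$.
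The chain of $v$ then gives $E_v$. Finally, $E_s$ contradicts the clauses $p_{s,i}$.
\end{proof}

\subsection{Duplicator's Positions}

It helps to think of the existential pebble game which characterises resolution
width \cite{AD}. Spoiler asks for values of variables, of which only a bounded
number can be remembered, and Duplicator tries to answer without falsifying a
clause. In the refutation above, Spoiler follows a path from the source while
remembering all $k$ properties. Following one property at a time does not work,
because Duplicator can lead Spoiler along a different path on each attempt. Jumping
ahead does not work either, because Duplicator can reply that the new vertex has no
properties. This reply plays the role of the dummy elements in \cite{VS}.

\begin{definition} \label{def: position}
A \emph{position} consists of a set of vertices $U$ and, for each $v\in U$, a set
$P(v)\subseteq[k]$ and an option $o(v)$, such that:
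\begin{enumerate}
\item if $s\in U$, then $P(s)=[k]$;
\item if $v\in U$ lies in layer $T$, then $o(v)\notin P(v)$;
\item if $v,v'\in U$ and $o(v)=v'$, then $P(v)=P(v')$;
\item no vertex equals $o(v)$ for two different $v\in U$.
\end{enumerate}
A vertex $v\in U$ is \emph{full} if $P(v)=[k]$. A vertex is \emph{active} if it is
full or equals $o(v)$ for some full $v$.
\end{definition}

A position induces an assignment to the variables owned by $U$. It sets $p_{v,i}=1$
iff $i\in P(v)$, sets $e_{v,o}=1$ iff $o=o(v)$, and satisfies the chain of $v$ as in
Section~\ref{s: prelims}.

Duplicator will need to steer the path away from certain vertices. A \emph{ban} is
a set $B$ of at most $D$ vertices with $s\notin B$.

\begin{definition}
Let $\theta\ge0$ be an integer and let $B$ be a ban. A position is
\emph{$(\theta,B)$-safe} if all its active vertices lie outside $B$ and in layers
$0,\dots,\theta$. An assignment is $(\theta,B)$-safe if it is a restriction of the
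assignment induced by such a position.
\end{definition}

Thus $\theta$ measures Spoiler's progress. Safety is preserved when we increase
$\theta$, shrink $B$ or restrict the assignment. It is also preserved when we add to
$B$ vertices which lie above layer $\theta$. Deleting vertices from a safe position
leaves a safe position, so for a safe assignment $\rho$ we may always take $U$ to be
the set of owners of $\dom(\rho)$. By conditions (1)--(3), a safe assignment
satisfies every clause of $F_{r,k}$ all of whose variables it assigns.

The lower bound uses only two further properties of the formula. The first is a
depth lower bound: Spoiler advances by at most one layer per move.

\begin{lemma} \label{lem: extend}
Let $\rho$ be $(\theta,B)$-safe, with $\theta<T$ and $|\rho|<3D$, and let $u$ be a
variable. Then $\rho$ has a $(\theta+1,B)$-safe extension with domain
$\dom(\rho)\cup\{u\}$.
\end{lemma}

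\begin{proof}
Take a $(\theta,B)$-safe position for $\rho$ with $|U|<3D$, and let $v$ own $u$. If
$v\in U$, then the position already gives $u$ a value. Otherwise we add $v$ to $U$.
If $v=s$ we put $P(v):=[k]$. If $v=o(v_0)$ for some $v_0\in U$, which is then
unique, we put $P(v):=P(v_0)$. In all other cases we put $P(v):=\emptyset$. So $v$
is full only if $v=s$ or $v$ was already active.

If $v$ lies in layer $T$, then it is not full, since $\theta<T$. We choose
$o(v)\notin P(v)$. Otherwise we choose for $o(v)$ a vertex of the next layer which
is not in $U\cup B$ and is not yet the chosen option of any vertex. Each old member
of $U$ and each member of $B$ rules out at most one candidate, so one of the $4D$
candidates remains. The result is a position. Apart from $s$, the only vertex which
can have become active is $o(v)$, and this happens only if $v$ is full. In that
case $o(v)$ lies in a layer at most $\theta+1$, and it is outside $B$ by choice.
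\end{proof}

The second property says that progress is lost unless $k$ variables are used to
record it.

\begin{lemma} \label{lem: forget}
Let $\rho$ be $(T,B)$-safe and let $\theta\ge0$. Suppose that fewer than $k$
variables in $\dom(\rho)$ are owned by vertices which lie outside $B$ and above
layer $\theta$. Then $\rho$ is $(\theta+k,B)$-safe.
\end{lemma}

\begin{proof}
We may assume that $\theta+k<T$. Let $W$ be the set of variables in question. Take a
$(T,B)$-safe position for $\rho$ in which $U$ is the set of owners of $\dom(\rho)$.
A full vertex above layer $\theta$ is outside $B$, so all its variables in
$\dom(\rho)$ belong to $W$. In particular there are fewer than $k$ such vertices,
and some layer $h\in\{\theta+1,\dots,\theta+k\}$ contains no full vertex. Since
$|W|<k$, there is also an $i\in[k]$ such that no variable of the form $p_{v,i}$
belongs to $W$.

Remove $i$ from $P(v)$ for every full vertex $v$ above layer $h$. This changes no
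variable in $\dom(\rho)$. Conditions (1), (2) and (4) of
Definition~\ref{def: position} clearly still hold. For (3), let $v,v'\in U$ with
$o(v)=v'$. If one of them was full, then both were. In this case they lie in
adjacent layers, neither of which is $h$, so either both or neither were changed.
No vertex has become active. All remaining full vertices lie below layer $h$, so
all active vertices lie in layers at most $h\le\theta+k$.
\end{proof}

\section{An Exponential Trade-off} \label{s: lb}

Let $n$ be the number of variables of $F_{r,k}$, let $m\ge2$, and put
\[
K:=24n^2\log m\qquad\text{and}\qquad\gamma:=\frac{m}{8nK}.
\]
Theorems~\ref{thm: circuits} and \ref{thm: cp} will follow from the next result.

\begin{theorem} \label{thm: main}
If $\gamma\ge2$, then every triangle refutation of $(F_{r,k},m)$ of length at most
$2^r$ has space greater than $\gamma^k/2$.
\end{theorem}

Until the end of Section~\ref{ss: strategy} we assume that $\gamma\ge2$, so that in
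particular $m>24$. We also fix a triangle refutation $M_0,\dots,M_L$ of
$(F_{r,k},m)$ with $L\le2^r$. By a line we always mean one of its at most $2^r$
lines.

We call the elements of $X$ \emph{boards}. Our first aim is to read off, on almost
every board, a refutation of $F_{r,k}$ itself in which each line is a shallow
decision tree. It is important that this refutation has the same configurations as
the original one.

\subsection{Removing the Gadget} \label{ss: clean}

We may assume that each $\beta_g$ takes at most $m^n+1$ values. Indeed, replace
every value $t$ of $\alpha_g$ or $\beta_g$ by $|\{x\in X\mid\alpha_g(x)\le t\}|$.
This does not change $\Delta_g$.

A \emph{pattern} is a pair $\pi=(\rho,a)$, where $\rho$ is an assignment and
$a\in[m]^{\dom(\rho)}$. Its domain and size are those of $\rho$. Restrictions of
patterns, and unions of patterns with disjoint domains, are taken in both
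components. We say that $y\in Y$ \emph{matches} $\pi$ if $y_{u,a_u}=\rho(u)$ for all
$u\in\dom(\rho)$. We say that $\pi$ \emph{lies on} the board $x$ if
$a=x_{\dom(\rho)}$, and in this case we also write $(\rho,x)$ for $\pi$. The
\emph{density} of a subset of $Y$ is its size divided by $|Y|$.

For a line $g$, a value $t$ of $\beta_g$ and a pattern $\pi$, we call the set of all
$y$ which match $\pi$ and have $\beta_g(y)=t$ a \emph{cell}.

\begin{lemma} \label{lem: clean}
There is a set $Y^*\subseteq Y$ such that every pattern is matched by a member of
$Y^*$, and the intersection of $Y^*$ with any cell is empty or has density at least
$m^{-3n}$.
\end{lemma}

\begin{proof}
Start with $Y$. While some cell meets the current set in a non-empty set of density
less than $m^{-3n}$, delete this intersection. Each cell is used at most once.
Since $r\le n$, the number of cells is at most $2^r(m^n+1)(2m+1)^n\le(12m^2)^n$. So
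the deleted set has density at most $(12/m)^n<2^{-n}$. On the other hand, the set
matching any given pattern has density at least $2^{-n}$.
\end{proof}

Fix such a set $Y^*$. For a line $g$ and a pattern $\pi$ define
\[
\val_g(\pi):=\min\{\beta_g(y)\mid y\in Y^*\text{ matches }\pi\}.
\]
Extending a pattern cannot decrease its value. For a board $x$ we define a Boolean
function $f_{g,x}$ on total assignments $z$ by
\[
f_{g,x}(z)=1\quad\Longleftrightarrow\quad\val_g(z,x)<\alpha_g(x).
\]
Equivalently, $f_{g,x}(z)=1$ iff there is a $y\in Y^*$ with $y[x]=z$ and
$(x,y)\in\Delta_g$. From this description and Lemma~\ref{lem: clean} we get the
following.

\begin{fact} \label{fact: sound}
Let $x$ be any board.
\begin{enumerate}
\item If $g$ is an axiom, then some clause of $F_{r,k}$ is falsified by every $z$
with $f_{g,x}(z)=1$.
\item If $g$ is inferred from $g'$ and $g''$, then
$f_{g,x}\le f_{g',x}\vee f_{g'',x}$.
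\item $f_{g_L,x}$ is the constant $1$.
\end{enumerate}
\end{fact}

To understand $f_{g,x}$ we look at the minimal ways of increasing a value.

\begin{definition}
Let $g$ be a line and let $\pi,\sigma$ be patterns with disjoint domains. We call
$\sigma$ \emph{critical} for $(g,\pi)$ if $\val_g(\pi\cup\sigma)>\val_g(\pi)$, but
$\val_g(\pi\cup\sigma')=\val_g(\pi)$ for every proper restriction $\sigma'$ of
$\sigma$.
\end{definition}

Critical patterns are non-empty. Every pattern which increases the value has a
critical restriction, and this gives us our second fact.

\begin{fact} \label{fact: stable}
If no critical pattern for $(g,(\rho,x))$ lies on $x$, then
$\val_g(z,x)=\val_g(\rho,x)$ for every total extension $z$ of $\rho$.
\end{fact}

The point of Lemma~\ref{lem: clean} is that it makes critical patterns rare. If
there were many, they would contain a sunflower-like family, and every dense set
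matching its core would also match one of its members. We give the calculation in
Appendix~\ref{a: few}.

\begin{lemma} \label{lem: few}
For every line $g$, pattern $\pi$ and $\ell\ge1$, at most $(2nK)^\ell$ patterns of
size $\ell$ are critical for $(g,\pi)$.
\end{lemma}

Call a board $x$ \emph{good} if, for every line $g$, the function $f_{g,x}$ has a
decision tree of depth at most $D$.

\begin{lemma} \label{lem: switch}
At least half of all boards are good.
\end{lemma}

\begin{proof}
Fix $g$. For a board $x$ we build a decision tree in stages. Let $\rho$ consist of
the answers received so far. If some critical pattern for $(g,(\rho,x))$ lies on
$x$, we choose one and query every variable in its domain. Otherwise we stop. In
the latter case $f_{g,x}$ is constant on the total extensions of $\rho$, by
Fact~\ref{fact: stable}. So the tree computes $f_{g,x}$.

The \emph{record} of a branch lists, for each stage, the critical pattern chosen
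and the answers received. We count the records, over all boards, of branches with
exactly $\ell$ queries. There are $2^{\ell-1}$ ways to divide $\ell$ into stage
sizes. The pattern $(\rho,x)$ at the start of a stage is determined by the earlier
part of the record: the pointers come from the critical patterns and the bits come
from the answers. By Lemma~\ref{lem: few}, a stage of size $\ell'$ can therefore be
filled in at most $(2nK)^{\ell'}2^{\ell'}$ ways. So there are at most $(8nK)^\ell$
records.

Each of these records prescribes $\ell$ coordinates of the board. Hence the
fraction of boards whose tree has depth greater than $D$ is at most
\[
\sum_{\ell>D}(8nK)^\ell m^{-\ell}=\sum_{\ell>D}\gamma^{-\ell}\le2^{-D}.
\]
There are at most $2^r$ lines and $D=3r$, so a union bound finishes the proof.
\end{proof}

\subsection{What a Single Line Can Remember} \label{ss: gap}

We now connect the lines to Duplicator's positions.

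\begin{definition}
A \emph{$(\theta,B)$-witness} for a line $g$ on a board $x$ is a $(\theta,B)$-safe
assignment $\rho$ with $|\rho|\le D$ which forces $f_{g,x}$. A witness for a set of
lines is a witness for one of its members.
\end{definition}

Informally, a line which has a witness, but only for large $\theta$, stores the
outcome of a subgame far along the path. We want to show that one line can do this
on only a $\gamma^{-k}$ fraction of the boards. In the language of \cite{VS}, every
stretch of $k$ layers forces a split of degree about $\gamma^k$. We need this to
remain true after many boards have been discarded, which leads to the following
notion.

\begin{definition}
Let $Z$ be a set of variables and let $\boards\subseteq X$ be a non-empty set of
boards which all agree on $Z$. We call $(\boards,Z)$ \emph{spread} if, for every set
of variables $J$ disjoint from $Z$ and every $a\in[m]^J$, at most a $(2/m)^{|J|}$
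fraction of the boards $x\in\boards$ have $x_J=a$.
\end{definition}

\begin{lemma} \label{lem: gap}
Let $(\boards,Z)$ be spread with $|Z|\le2r+1$, let $B$ be a ban and let
$\theta\ge0$. Suppose that the owner of each variable in $Z$ belongs to $B$ or lies
in a layer at most $\theta$. Then, for every line $g$, all but a $\gamma^{-k}$
fraction of the boards $x\in\boards$ have the following property: if $g$ has an
$(H,B)$-witness on $x$, then it has a $(\theta+k,B)$-witness on $x$.
\end{lemma}

We cannot simply repeat the proof of Lemma~\ref{lem: switch}. That would require a
union bound over the $2^{|Z|}$ assignments to $Z$, which is far too expensive.
Instead we use the fact that $\alpha_g$ orders the boards, so that a single
assignment can serve all of them.

\begin{proof}
Let $X_g\subseteq X$ be the set of boards on which $g$ has an $(H,B)$-witness. Let
$I$ be a set of at most $D$ variables, and let $a\in[m]^I$ be the restriction of
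some board in $X_g$. We first construct a $(T,B)$-safe assignment $\rho_{I,a}$ with
domain $I$ such that
\begin{equation} \label{eq: uniform}
\val_g(\rho_{I,a},a)<\alpha_g(x)\qquad\text{for every $x\in X_g$ with $x_I=a$.}
\end{equation}
Among the boards $x\in X_g$ with $x_I=a$, choose a board $x^*$ which minimises
$\alpha_g$. Let $\rho^*$ be an $(H,B)$-witness for $g$ on $x^*$. We apply
Lemma~\ref{lem: extend} at most $D$ times to extend $\rho^*$ to an assignment
$\rho^+$ whose domain contains $I$. Since $T=H+D$, this is possible and $\rho^+$ is
$(T,B)$-safe. Let $\rho_{I,a}$ be the restriction of $\rho^+$ to $I$. If $z$ is a
total extension of $\rho^+$, then $f_{g,x^*}(z)=1$, and so
\[
\val_g(\rho_{I,a},a)\le\val_g(z,x^*)<\alpha_g(x^*).
\]
By the choice of $x^*$ this gives (\ref{eq: uniform}). We fix one such assignment
for each pair $(I,a)$.

Now let $x\in\boards\cap X_g$. Starting from $I:=Z$, we repeat the following.
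\begin{enumerate}
\item If $|I\setminus Z|\ge k$, we stop and \emph{fail}.
\item Otherwise $|I|\le2r+k\le D$, and we put $\rho:=\rho_{I,x_I}$. If no critical
pattern for $(g,(\rho,x))$ lies on $x$, we stop and \emph{succeed}.
\item Otherwise we choose such a critical pattern and add its domain to $I$.
\end{enumerate}

Suppose that we succeed. By Fact~\ref{fact: stable} and (\ref{eq: uniform}), every
total extension $z$ of $\rho$ has $\val_g(z,x)=\val_g(\rho,x)<\alpha_g(x)$. So
$\rho$ forces $f_{g,x}$. Moreover, $\rho$ is $(T,B)$-safe and assigns fewer than $k$
variables outside $Z$. By our assumption on $Z$, Lemma~\ref{lem: forget} applies,
and $\rho$ is a $(\theta+k,B)$-witness.

It remains to count the boards on which we fail. The record of such a board is the
sequence of critical patterns chosen; let $\ell\ge k$ be their total size. All boards
in $\boards$ agree on $Z$. So at each stage the pair $(I,x_I)$, and with it the
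pattern $(\rho,x)$, is determined by the earlier part of the record. By
Lemma~\ref{lem: few} there are at most $2^{\ell-1}(2nK)^\ell$ records of total size
$\ell$. Each of them prescribes $\ell$ coordinates outside $Z$. As $(\boards,Z)$ is
spread, the fraction of $\boards$ on which we fail is at most
\[
\sum_{\ell\ge k}2^{\ell-1}(2nK)^\ell\Bigl(\frac2m\Bigr)^{\ell}
=\frac12\sum_{\ell\ge k}\gamma^{-\ell}\le\gamma^{-k}. \qedhere
\]
\end{proof}

\subsection{Duplicator's Search} \label{ss: strategy}

Duplicator now performs a binary search through the refutation, while holding a set
of boards. Each round splits this set in two and, as in the lower bound game of
\cite{VS}, play continues on only one of the parts. Discarding boards may reveal
some of the pointers. Duplicator responds by banning those of their owners which
lie ahead, so that what has been revealed is of no use further along the path.

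We keep score as follows. If the boards in $\boards$ agree on $Z$, put
\[
\wt(\boards,Z):=\frac{|\boards|}{m^n}\Bigl(\frac m2\Bigr)^{|Z|}.
\]
Since $|\boards|\le m^{n-|Z|}$, we always have
\begin{equation} \label{eq: weight}
\wt(\boards,Z)\le2^{-|Z|}.
\end{equation}

\begin{lemma} \label{lem: restore}
Let $\boards$ be a non-empty set of boards which agree on $Z$. Then there are
$\boards'\subseteq\boards$ and $Z'\supseteq Z$ such that $(\boards',Z')$ is spread
and $\wt(\boards',Z')\ge\wt(\boards,Z)$.
\end{lemma}

\begin{proof}
Consider all pairs $(\boards',Z')$ such that $\boards'\subseteq\boards$,
$Z'\supseteq Z$ and the boards in $\boards'$ agree on $Z'$. Choose one of largest
weight. If $J$ and $a$ showed that it is not spread, then
$(\{x\in\boards'\mid x_J=a\},Z'\cup J)$ would have larger weight.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Suppose that $|M_t|\le\gamma^k/2$ for every $t$. After round $j$, where
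$0\le j\le r$, Duplicator holds times $t_0<t_1$, a spread pair $(\boards,Z)$ in which
every board is good, and a set of vertices $B$. These have the following
properties.
\begin{enumerate}
\item $t_1-t_0\le2^{r-j}$ and $\wt(\boards,Z)\ge2^{-2j-1}$.
\item $s\notin B$, and every vertex in $B$ owns a variable in $Z$. The owner of each
variable in $Z$ belongs to $B$ or lies in a layer at most $jk$.
\item On every board in $\boards$, the set $M_{t_0}$ has no $(H,B)$-witness.
\item On every board in $\boards$, the set $M_{t_1}$ has a $(jk,B)$-witness.
\end{enumerate}
Properties (1) and (2), together with Equation~(\ref{eq: weight}), give
$|B|\le|Z|\le2r+1\le D$. So $B$ is a ban.

\smallskip\noindent\underline{The start.}
For $j=0$ put $t_0:=0$ and $t_1:=L$. Obtain $(\boards,Z)$ by applying
Lemma~\ref{lem: restore} to the set of good boards and the empty set of variables.
Let $B$ consist of the owners of $Z$ other than $s$. Then (1) follows from
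Lemma~\ref{lem: switch}, and (2) is clear. Property (3) holds because $M_0$ is empty.
Property (4) holds because, by Fact~\ref{fact: sound}, the empty assignment is a
$(0,B)$-witness for $g_L$.

\smallskip\noindent\underline{A round.}
Suppose that $t_1-t_0\ge2$ after round $j$, so that $j<r$. Let
$t:=\lfloor(t_0+t_1)/2\rfloor$. We apply Lemma~\ref{lem: gap}, with $\theta=jk$, to
each line in $M_t$. Since $|M_t|\gamma^{-k}\le1/2$, at least half of the boards in
$\boards$ are of one of the following two types.
\begin{enumerate}
\item[(a)] $M_t$ has no $(H,B)$-witness on the board.
\item[(b)] $M_t$ has a $((j+1)k,B)$-witness on the board.
\end{enumerate}
Duplicator keeps the boards of the more frequent type, which decreases the weight
by a factor of at most four. For type (a) we put $t_0:=t$, and for type (b) we put
$t_1:=t$. We then apply Lemma~\ref{lem: restore}, and we add to $B$ every vertex
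above layer $(j+1)k$ which owns a new variable of $Z$.

Properties (1) and (2) now hold for $j+1$. Enlarging $B$ creates no new witnesses,
so (3) holds. The newly banned vertices lie above layer $(j+1)k$, so every
$((j+1)k,B)$-witness survives and (4) holds.

\smallskip\noindent\underline{The end.}
After at most $r$ rounds we have $t_1=t_0+1$. Choose any $x\in\boards$. By (4), some
$g\in M_{t_1}$ has a $(kr,B)$-witness $\rho$ on $x$. Since $kr\le H$, property (3)
shows that $g\notin M_{t_0}$. So $g$ is the line added at time $t_1$. As $H=kr+2D$,
Lemma~\ref{lem: extend} lets us extend $\rho$ by any $2D$ variables, chosen one after
another, and stay $(H,B)$-safe.

Suppose that $g$ is an axiom, and let $C$ be the clause given by
Fact~\ref{fact: sound}. Extend $\rho$ safely to $\vars(C)$. The extension satisfies
$C$ and forces $f_{g,x}$, which is impossible.

So $g$ is inferred from some $g',g''\in M_{t_0}$. As $x$ is good, $f_{g',x}$ and
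$f_{g'',x}$ have decision trees of depth at most $D$. We follow both trees, extending
$\rho$ safely whenever an unassigned variable is queried. This yields an
$(H,B)$-safe assignment which forces $f_{g,x}$ and reaches a leaf of each tree. By
Fact~\ref{fact: sound}, one of these leaves is labelled $1$. The answers along the
branch to this leaf form an $(H,B)$-witness for $g'$ or $g''$ on $x$. This
contradicts (3).
\end{proof}

\subsection{Choosing the Parameters}

\begin{proof}[Proof of Theorems~\ref{thm: circuits} and \ref{thm: cp}]
Given $\varepsilon$, choose an integer $A>10$ with $3A+5\le3(1+\varepsilon)(A-10)$,
and put $\delta:=1/(3A+6)$. For $\varepsilon=1$ we may take $A=22$. Given $c$ and
$N$, put
\[
k:=\Bigl\lfloor\frac{(3A+5)c}{A-10}\Bigr\rfloor+1,\qquad
r:=\bigl\lfloor N^{1/(3A+4)}\bigr\rfloor,\qquad m:=r^A .
\]
Then $k$ is a constant with $2\le k\le3(1+\varepsilon)c+1$. We take $N$ to be large
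in terms of $\varepsilon$ and $c$, so that in particular $k\le r$ and
$r^{3A+4}\le N\le r^{3A+5}$.

Apply Lemma~\ref{lem: transfer} to $F_{r,k}$ and the refutation from
Lemma~\ref{lem: narrow}. Both $n$ and $|F_{r,k}|$ are $O(r^3)$, so
$|F_{r,k}|m^3+nm\le N$. We add unused inputs to the function until it has exactly $N$
variables. The circuit and the resolution refutation have size
\[
O(r^3m^{k+3})\le N^{(k+3)/3}\le N^{(1+\varepsilon)c+2}.
\]

For the lower bounds, note that $8nK=O(r^9\log r)$, so $\gamma\ge r^{A-10}\ge2$.
Since $(A-10)k>(3A+5)c$, we get $\gamma^k/2\ge N^c+2$. Consider a monotone real
circuit of size $L$, or a semantic cutting planes refutation of length $L$, whose
space is at most $N^c$. By Lemma~\ref{lem: transfer} and Theorem~\ref{thm: main} we
have $3L>2^r$. Finally, $N^\delta\le r^{(3A+5)/(3A+6)}\le r-2$, and so
$L\ge2^{N^\delta}$.
\end{proof}

\section{Conclusion} \label{s: con}

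We have shown that no fixed polynomial amount of memory is enough to simulate
polynomial-size monotone circuits, or polynomial-length cutting planes refutations,
without an exponential slow-down. The range of space covered by our bounds is close
to optimal. The proof forces splits resembling those of \cite{VS}, where
nothing can be reused, in models in which many results can be stored. The step
which makes this possible is Lemma~\ref{lem: gap}, which limits the number of parts
of a split that one stored value can account for.

We have not tried to optimise $\delta$, and the size of the index gadget keeps it
small. It would be interesting to know whether the lower bounds can be raised to
$2^{N^{1-o(1)}}$, and whether a familiar dynamic programming problem shows the same
behaviour as our functions.

Another direction is to allow stronger lines. The proof of Lemma~\ref{lem: gap}
relies on a line inducing a single order on the boards. This fails for disjunctions
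of inequalities, and our argument does not cover proof systems with such lines.

\appendix

\section{Proof of Lemma~\ref{lem: few}} \label{a: few}

We use Janson's inequality in the following form.

\begin{theorem}[{\cite[Theorem 2.14]{JLR}}] \label{thm: janson}
Let $R$ be a random subset of a finite set, in which elements are included
independently. Let $(S_a)_a$ be a finite family of non-empty subsets of this set. Put
\[
\mu:=\sum_a\Pr[S_a\subseteq R]\qquad\text{and}\qquad
\Lambda:=\sum_{S_a\cap S_{a'}\neq\emptyset}\Pr[S_a\cup S_{a'}\subseteq R],
\]
where the second sum is over ordered pairs $(a,a')$, including those with $a=a'$. If
$\mu>0$, then the probability that $R$ contains no $S_a$ is at most
$\exp(-\mu^2/(2\Lambda))$.
\end{theorem}

\begin{lemma}[Lemma~\ref{lem: few} restated]
For every line $g$, pattern $\pi$ and $\ell\ge1$, at most $(2nK)^\ell$ patterns of
size $\ell$ are critical for $(g,\pi)$.
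\end{lemma}

\begin{proof}
There are at most $(2n)^\ell$ assignments of size $\ell$. Fix one, say $\rho$, whose
domain $J$ is disjoint from that of $\pi$. Let $\mathcal A$ be the set of all
$a\in[m]^J$ such that $(\rho,a)$ is critical for $(g,\pi)$. It suffices to show that
$|\mathcal A|\le K^\ell$, so suppose otherwise.

Choose a largest set $J_0\subseteq J$ for which there is an $a_0\in[m]^{J_0}$ such
that
\[
\mathcal A_0:=\{a\in\mathcal A\mid a_{J_0}=a_0\}
\]
has more than $K^{|J\setminus J_0|}$ members. The empty set has this property and $J$
does not. So $J_0$ exists and $J_1:=J\setminus J_0$ is non-empty. By maximality, for
every non-empty $Q\subseteq J_1$ and every $a\in\mathcal A_0$, the number of
$a'\in\mathcal A_0$ with $a'_Q=a_Q$ is at most
\begin{equation} \label{eq: link}
K^{|J_1|-|Q|}\le K^{-|Q|}\,|\mathcal A_0| .
\end{equation}

Choose $y\in Y$ uniformly at random, and let $R$ be the set of pairs
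$(u,b)\in J_1\times[m]$ with $y_{u,b}=\rho(u)$. Each pair belongs to $R$
independently with probability $1/2$. For $a\in\mathcal A_0$ put
$S_a:=\{(u,a_u)\mid u\in J_1\}$. In the notation of Theorem~\ref{thm: janson} we have
$\mu=|\mathcal A_0|2^{-|J_1|}$. We group the pairs $(a,a')$ by the set
$Q\subseteq J_1$ on which they agree. Using (\ref{eq: link}) and $2n/K\le1$, we get
\[
\Lambda\le|\mathcal A_0|^2\sum_{\emptyset\neq Q\subseteq J_1}K^{-|Q|}\,2^{|Q|-2|J_1|}
=\mu^2\Bigl(\bigl(1+\tfrac2K\bigr)^{|J_1|}-1\Bigr)\le\frac{4n\mu^2}{K}.
\]
So the set of $y$ for which $R$ contains no $S_a$ has density at most
\[
\exp\bigl(-K/(8n)\bigr)=\exp(-3n\log m)<m^{-3n}.
\]

Let $\sigma_0$ be the common restriction to $J_0$ of the patterns $(\rho,a)$ with
$a\in\mathcal A_0$. It is a proper restriction of a critical pattern, so
$\val_g(\pi\cup\sigma_0)=\val_g(\pi)$. Hence the set of all $y\in Y^*$ which match
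$\pi\cup\sigma_0$ and have $\beta_g(y)=\val_g(\pi)$ is non-empty. It is the
intersection of $Y^*$ with a cell, so by Lemma~\ref{lem: clean} it has density at
least $m^{-3n}$. It therefore contains a $y$ for which $S_a\subseteq R$ for some
$a\in\mathcal A_0$. This $y$ matches $\pi\cup(\rho,a)$, and so
$\val_g(\pi\cup(\rho,a))\le\val_g(\pi)$. But $(\rho,a)$ is critical, a contradiction.
\end{proof}

\end{document}
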